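\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title{Smoothings with bounded Milnor number and symplectic surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a normal surface singularity has a smoothing with Milnor
number $\mu$. We show that it has a partial resolution with at most
$54\mu$ exceptional curves, on which every singular point is a
quotient singularity or admits a rational homology disk smoothing. If
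the smoothing is $\Q$-Gorenstein, then the resolution graph has at
most $20(\mu+1)$ nodes, even when counted with multiplicity. Thus the
restriction on the shape of the graph in Wahl's conjecture, which
concerns $\mu=0$, has a counterpart for every Milnor number. The same
method shows that replacing a curve configuration in a projective
surface of nonnegative Kodaira dimension with a Milnor fiber always
gives a 4-manifold with $c_1^2<3c_2$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $C$ be a connected configuration of symplectic surfaces in a
closed symplectic 4-manifold $X$, with orthogonal intersections and
negative definite intersection graph $\Gamma$. If a normal surface
singularity $(S,0)$ with resolution graph $\Gamma$ has a smoothing
with Milnor fiber $W$, then one can form the 4-manifold
\[
X_C=(X-{\rm int}\,\nu C)\cup W.
\]
H.~Park and Stipsicz \cite{PS}, confirming a conjecture of Gay and
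Stipsicz \cite{GS}, proved that $X_C$ is symplectic for a suitable
gluing. The prototype of this surgery is the rational blow-down
\cite{FS, JP, Sym}, where the Milnor number $\mu=b_2(W)$ is zero. The
operation is most effective when $\mu$ is small and $\Gamma$ is large,
so one would like to know which graphs can occur for a given $\mu$. A
second question, raised at the end of \cite{PS}, is how close to the
Bogomolov--Miyaoka--Yau (BMY) line $c_1^2=3c_2$ the surgery can lead.

The first question has a long history for $\mu=0$. A singularity
having such a smoothing is called a \emph{$\Q$HD singularity}, since
its Milnor fiber is a rational homology disk. Stipsicz, Szab\'o and
Wahl \cite{SSW} found strong lattice theoretic restrictions on the
graph, but these do not bound the number of nodes. Bhupal and Stipsicz
\cite{BS} listed the weighted homogeneous examples, and Wahl
\cite{W11} conjectured that there are no others; in particular the
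graph should have at most one node. This conjecture was recently
proved by Beke, Park, Shin and Stipsicz \cite{BPSS} and by Park and
Shin \cite{PSh}. It is a holomorphic phenomenon, as the corresponding
statement for Stein fillings is false \cite{BPS}.

For $\mu>0$, all smoothings of quotient singularities are described by
partial resolutions \cite{KSB}. Koll\'ar \cite{K91} conjectured a
similar description for rational singularities, but the finite
generation statement on which it rests fails in general \cite{Comp}.
We are not aware of an earlier bound on the shape of $\Gamma$ which
holds for all smoothings of a given positive Milnor number. The aim of
this paper is to give one. Informally, a smoothing with small Milnor
number can only remove a complicated graph if most of the complication
consists of pieces that can be rationally blown down.

To state the results precisely, recall that a \emph{partial
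resolution} of $(S,0)$ is a proper bimeromorphic map $S'\to S$ from a
normal surface.

\begin{theorem}\label{thm:main}
Suppose that the normal surface singularity $(S,0)$ has a smoothing
with Milnor number $\mu$. Then there is a partial resolution $S'\to S$
with at most $54\mu$ exceptional curves, such that every singular
point of $S'$ is a quotient singularity or a $\Q$HD singularity.
\end{theorem}

There is no rationality or Gorenstein assumption here. Together with
\cite{BPSS, PSh}, the theorem says that after deleting at most $54\mu$
vertices from a suitable resolution graph, only graphs of quotient
singularities and graphs from the list of \cite{BS} remain. The linear
growth in $\mu$ is optimal, and the number of singular points of $S'$
cannot be bounded; see Section~\ref{sec:example}.

Under a condition on the Milnor fiber, the whole graph is controlled.
If the vertex $v$ of $\Gamma$ has genus $g_v$ and valency $d_v$, put
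\[
c(\Gamma)=\sum_v \max\{0,\ 2g_v+d_v-2\}.
\]
Every node (vertex of valency at least three) contributes to this sum.

\begin{theorem}\label{thm:gor}
Suppose that $(S,0)$ has a smoothing with Milnor number $\mu$ whose
Milnor fiber has torsion first Chern class. Then the graph $\Gamma$ of
the minimal good resolution satisfies
\[
c(\Gamma)\leq 20(\mu+1).
\]
In particular, for each $\mu$ these graphs, together with their genus
decorations, have only finitely many homeomorphism types.
\end{theorem}

The hypothesis holds for every $\Q$-Gorenstein smoothing, hence for
all smoothings of Gorenstein singularities, and also whenever $\mu=0$.
The bound does not depend on the index, although passing to the index
one cover multiplies $\mu+1$ by the index.

We now turn to the second question. For a closed oriented 4-manifold
we write $c_2=e$ and $c_1^2=2e+3\sigma$, where $e$ is the Euler
characteristic and $\sigma$ the signature. Whether every symplectic
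4-manifold of nonnegative Kodaira dimension satisfies
$c_1^2\leq 3c_2$ is an open problem, even in the simply connected case
(cf.\ \cite{FHP}). The manifold $X_C$ has no reason to be complex,
even when $X$ and $C$ are. Nevertheless, the surgery cannot cross the
BMY line, and cannot even reach it.

\begin{theorem}\label{thm:bmy}
Let $X$ be a smooth complex projective surface, and $C\subset X$ a
simple normal crossing curve whose graph is that of a good resolution
of a singular point $(S,0)$. Let $W$ be any Milnor fiber of $(S,0)$.
Assume that either
\begin{enumerate}
\item[(a)] $X$ has nonnegative Kodaira dimension, or
\item[(b)] $X-C$ has nonnegative logarithmic Kodaira dimension and
  $c_1(W)$ is torsion.
\end{enumerate}
Then $c_1^2(X_C)<3c_2(X_C)$, for every choice of the gluing.
\end{theorem}

For rational blow-downs along chains this follows at once from the
orbifold BMY inequality. In Theorem~\ref{thm:bmy} the singularity need
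not be log canonical, and $C$ may contain curves of any genus.

The idea of the proofs is the following. A relative minimal model of
the smoothing replaces the singular point with a union of projective
surfaces and curves. This cuts the Milnor fiber into pieces, and the
circle bundles along which they are glued have zero Euler
characteristic. By the logarithmic BMY inequality, each surface piece
has nonnegative Euler characteristic, which bounds its volume. The
volume in turn bounds the number of bicanonical sections, and the
nodes of $\Gamma$ produce such sections. The use of relative minimal
and canonical models for smoothings goes back to Koll\'ar and
Shepherd-Barron \cite{KSB}. Orbifold BMY inequalities were applied to
degenerations by Hacking and Prokhorov \cite{HP}, among others, and
their local analogues were studied by Wahl \cite{W94}. Our proofs do
not use \cite{BPSS, PSh}, and we have not tried to optimize the
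constants.

Section~\ref{sec:log} contains the inequalities for log surfaces, and
in Section~\ref{sec:model} we decompose the Milnor fiber.
Theorems~\ref{thm:main} and~\ref{thm:gor} are proved in
Section~\ref{sec:nodes}, and Theorem~\ref{thm:bmy} in
Section~\ref{sec:surgery}. Two examples are given in
Section~\ref{sec:example}. Homology and cohomology are taken with
rational coefficients.

\section{Log surfaces}
\label{sec:log}

We begin with the type of surface that occurs in a minimal model of a
smoothing.

\begin{definition}
A {\bf log surface} is a pair $(Y,D)$, where $Y$ is a normal
projective surface with quotient singularities and $D$ is a reduced
curve with smooth components, subject to two conditions. On the smooth
part of $Y$ the curve $D$ has normal crossings. At a singular point
$p\in D$ of $Y$ the pair is isomorphic to $(\C^2,\{x=0\})/\Z_{k_p}$,
with the group acting freely off the origin.
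\end{definition}

These are the divisorially log terminal (dlt) surface pairs with
reduced boundary. We write
\[
Y^\circ=Y-D,\qquad L=K_Y+D,\qquad \delta(Y,D)=3e(Y^\circ)-L^2 .
\]
Let $E$ be a component of $D$, of genus $g_E$. Suppose that it meets
the other components in the points $q_1,\ldots,q_{n_E}$ and contains
$s_E$ singular points $p$ of $Y$. The adjunction formula reads
\begin{equation}\label{eq:adj}
L|_E=K_E+\sum_i q_i+\sum_p\Bigl(1-\frac1{k_p}\Bigr)p .
\end{equation}
Define the \emph{weight} of $E$ as
\[
w(E)=3g_E-3+\tfrac32 n_E+s_E .
\]
Since $\frac12\leq 1-\frac1{k_p}<1$, taking degrees in \eqref{eq:adj}
gives the following.

\begin{lemma}\label{lem:weight}
If $L\cdot E\geq0$, then $w(E)\geq0$ and $2g_E-2+n_E+s_E\geq0$. If
$L\cdot E>0$ and $n_E\geq1$, then $w(E)\geq\frac12$. If $L\cdot E=0$
and $n_E\geq1$, then $E$ is rational and $(n_E,s_E)$ equals $(2,0)$ or
$(1,2)$. \qed
\end{lemma}

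We use the logarithmic BMY inequality (cf.\ \cite{Mi}) in the form
given by Langer. The bracket below is his orbifold Euler number of the
pair $(Y,(1-\epsilon)D)$.

\begin{theorem}[{\cite[Theorem~0.1]{La}}]\label{thm:langer}
Let $(Y,D)$ be a log surface, let $\ell$ be the number of double
points of $D$, and let $G_p$ be the local fundamental group at $p\in Y$.
If $\epsilon\in[0,1]$ is rational and a positive multiple of
$L-\epsilon D$ is linearly equivalent to an effective divisor, then
\[
(L-\epsilon D)^2\leq 3\Bigl[e(Y^\circ)-\sum_{p\in Y^\circ}
\Bigl(1-\frac1{|G_p|}\Bigr)-\epsilon\, L\cdot D+\epsilon^2\ell\Bigr].\qed
\]
\end{theorem}

\begin{corollary}\label{cor:delta}
If a positive multiple of $L$ is effective, then $\delta(Y,D)\geq0$.
The inequality is strict if $Y^\circ$ is singular, or if $L$ is big
and $L\cdot D>0$.
\end{corollary}
\begin{proof}
All but the last claim follow by taking $\epsilon=0$. If $L$ is big,
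we can take any small $\epsilon>0$, and obtain
$\delta(Y,D)\geq\epsilon\,L\cdot D+\epsilon^2(D^2-3\ell)$.
\end{proof}

The next result bounds the boundary of a log surface by the Euler
characteristic of its interior. The second half of the proof is an
estimate of Noether type, in the spirit of \cite{TZ}.

\begin{proposition}\label{prop:weight}
If $L$ is nef and big and $L\cdot D>0$, then
\[
\sum_{E\subset D}w(E)\leq 13\,e(Y^\circ).
\]
\end{proposition}
\begin{proof}
Let $\Lambda$ be the reduced divisor on $D$ formed by the singular
points of $Y$. Taking residues gives an exact sequence
\[
0\to\cO_Y(K_Y+L)\to\cO_Y(2L)\to\omega_D^{\otimes2}(\Lambda)\to0 .
\]
Indeed, at a point of $\Lambda$ of order $k$, the residues of the
invariant forms $h(x,y)(\frac{dx}x\wedge dy)^{\otimes2}$ are the
invariant forms $h(0,y)(dy)^{\otimes2}$. In the coordinate $z=y^k$ on
$D$ these are the multiples of $(dz)^{\otimes2}/z$. By
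Kawamata--Viehweg vanishing $H^1(Y,K_Y+L)=0$, so Riemann--Roch on the
nodal curve $D$ gives
\begin{equation}\label{eq:lower}
h^0(2L)\geq\chi(\omega_D^{\otimes2}(\Lambda))=\sum_E w(E).
\end{equation}

We claim that
\begin{equation}\label{eq:upper}
h^0(2L)\leq\max\{4L^2+2,\ 4\}.
\end{equation}
We may assume $h^0(2L)\geq2$. On the minimal resolution $\tilde Y$ of
$Y$ the pull-back of $L$, still denoted by $L$, has the form
\[
L=K_{\tilde Y}+\tilde D+\sum_R(1-\alpha_R)R,\qquad 0<\alpha_R\leq1,
\]
where $R$ runs through the exceptional curves. Write
$2L\sim_\Q M+G$, where $M$ is the movable part of $|\lfloor2L\rfloor|$
and $G$ is an effective $\Q$-divisor. Both $M$ and $L$ are nef, so
$M^2\leq4L^2$. If $|M|$ maps $\tilde Y$ onto a surface, then the
degree of the image is at least $h^0(2L)-2$ and at most $M^2$, which
gives \eqref{eq:upper}.

Otherwise $M\equiv aF$, where $F$ is an irreducible general member of
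a pencil, and $h^0(2L)\leq a+1$. If $F^2>0$, then $a\leq M^2\leq4L^2$.
Suppose that $F^2=0$ and put $\lambda=L\cdot F$. Then $\lambda>0$ and
$a\lambda\leq2L^2$, so we are done unless $\lambda<\frac12$. Let $R$ be
an exceptional curve with $R\cdot F>0$, let $b=-R^2$, and let
$\gamma_R$ be its coefficient in $G$. The equation $L\cdot R=0$ gives
$\alpha_R\leq2/b$ by adjunction, and it also gives
$aF\cdot R\leq\gamma_Rb$. Hence $\alpha_R\,F\cdot R\leq2\gamma_R/a$.
The sum of $\gamma_R$ over these curves is at most
$G\cdot F=2\lambda$. Now
\[
\lambda+\sum_R\alpha_R\,F\cdot R=\Bigl(K_{\tilde Y}+\tilde D+\sum_R R\Bigr)\cdot F
\]
is a positive integer, so $1\leq\lambda+4\lambda/a<\frac12+\frac2a$.
Therefore $a\leq3$, and \eqref{eq:upper} is proved.

By Corollary~\ref{cor:delta} we have $0<L^2<3e(Y^\circ)$. Thus
$e(Y^\circ)\geq1$ and $h^0(2L)\leq12e(Y^\circ)+1\leq13e(Y^\circ)$.
Together with \eqref{eq:lower} this concludes the proof.
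\end{proof}

\section{Decomposing the Milnor fiber}
\label{sec:model}

Fix a smoothing of $(S,0)$ with Milnor fiber $W$. Recall that
$b_1(W)=0$ by a theorem of Greuel and Steenbrink \cite{GrSt}. By
Looijenga's globalization theorem \cite[Appendix]{Lo}, the smoothing is
the germ at a point $o$ of a flat projective family $\cP$ over a smooth
curve. We denote the local parameter by $t$ and the fibers by $P_t$,
and may assume that $o\in P_0$ is the only singular point of any
fiber. These properties, and the Milnor fiber, are preserved by base
change. After a suitable base change, semistable reduction followed by
the minimal model program over $\cP$ \cite[Chapter~7]{KM} gives a
projective birational morphism $\pi\colon\cY\to\cP$ such that
\begin{itemize}
\item $\pi$ is an isomorphism over $\cP-\{o\}$,
\item $\cY$ is $\Q$-factorial and terminal, the central fiber
  $Y=Y_0+Y_1+\cdots+Y_m$ is reduced, and $(\cY,Y)$ is dlt, and
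\item $L=K_\cY+Y$ is $\pi$-nef.
\end{itemize}
Here $Y_0$ is the strict transform of $P_0$. By the base point free
theorem $L$ is $\pi$-semiample, and defines a birational morphism
$\psi\colon\cY\to\cY^c$ onto the relative canonical model. Let $D_j$
be the curve along which $Y_j$ meets the other components. For
$p\in Y$ let $W_p$ be the local Milnor fiber of $t$ at $p$.

The following description is standard; we recall the argument.

\begin{lemma}\label{lem:local}
Each $(Y_j,D_j)$ is a log surface, with $L|_{Y_j}=K_{Y_j}+D_j$. The
local Milnor fibers are connected. If $p$ lies on more than one
component of $Y$, then $e(W_p)=0$. Otherwise $e(W_p)=1+\mu_p$, where
$\mu_p=b_2(W_p)$ vanishes at the smooth points of $Y$.
\end{lemma}
\begin{proof}
Since $\cY$ has isolated singularities, dlt adjunction shows that
$Y_j$ is normal and $(Y_j,D_j)$ is dlt, with the stated log canonical
class. On a single component we apply \cite{GrSt}. A point on three
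components is a log canonical center, so there $\cY$ is smooth and
$t=xyz$.

Suppose that $p$ lies on exactly two components. Take the local cyclic
cover, unramified off $p$, on which they become Cartier, with
equations $x$ and $y$ chosen so that $t=xy$. By adjunction the curve
$\{x=y=0\}$ is the boundary of a purely log terminal surface pair, so
it is smooth. Hence the cover is smooth, and $W_p$ is a free quotient
of the product of an annulus and a disk.
\end{proof}

A component $Y_j$ with $j\geq1$ is called \emph{big} if
$L^2\cdot Y_j>0$. The other components with $j\geq1$ are the divisors
contracted by $\psi$.

\begin{lemma}\label{lem:negative}
If $A=\sum_{j\geq1}a_jY_j$, then $A^2\cdot L\leq0$, and equality
implies that $a_j=0$ for every big $Y_j$. In particular, a big
component satisfies $L\cdot D_j=-L\cdot Y_j^2>0$.
\end{lemma}
\begin{proof}
Over an affine neighbourhood of $o$, take a general member $\Sigma$ of
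a free multiple of $L$. It is a normal surface on which $\pi$ is
generically finite. The curves $\Sigma\cap Y_j$ ($j\geq1$) are
contracted by $\pi$, have no common components, and are nonempty for
big $Y_j$. Their components span a negative definite lattice, and the
claim follows.
\end{proof}

The fiber $F=\pi^{-1}(o)$ is the union of $Y_1,\ldots,Y_m$ and of a
curve $B\subset Y_0$ having no component in $D_0$ (unless $F$ is a
point). Let $r\geq0$ be the number of components of $B$. By a
\emph{block} we mean either a connected component of
$Y_1\cup\cdots\cup Y_m$, or a singular point of $Y_0-D_0$. Denote the
blocks by $Z_i$.

Choose disjoint regular neighbourhoods of the blocks and intersect them
with $\{|t|\leq\eta\}$ for a very small $\eta$. The resulting set $V_i$
is homotopy equivalent to $Z_i$, and $V_i-Y$ fibers over the punctured
disk. Its fiber will be denoted by $W_i$, and we put $\mu_i=b_2(W_i)$.
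The 4-manifold $W_i$ is connected, because $Z_i$ and the local Milnor
fibers are. Let $N\subset Y_0$ be the preimage of a small conical
neighbourhood of $o\in P_0$, and let $N^\circ$ be the complement in $N$
of the chosen neighbourhoods of the blocks. The family is smooth along
$N^\circ$, therefore
\[
W=N^\circ\cup\bigcup_iW_i .
\]

\begin{proposition}\label{prop:decomp}
Each $Z_i\cap Y_0$ is connected, $b_1(W_i)=0$, and
\begin{equation}\label{eq:mu}
\mu=r+\sum_i\mu_i .
\end{equation}
If $Z_i$ is two-dimensional, then
\begin{equation}\label{eq:euler}
\mu_i+1=\sum_{Y_j\subset Z_i}e(Y_j^\circ)+\sum_p\mu_p ,
\end{equation}
where $p$ runs through the singular points of these $Y_j^\circ$. All
terms on the right are nonnegative.
\end{proposition}
\begin{proof}
Both $N^\circ$ and $W_i$ are connected and $b_1(W)=0$, so
$\partial W_i$ is connected. This 3-manifold bounds a regular
neighbourhood of $Z_i\cap Y_0$ in $Y_0$, hence $Z_i\cap Y_0$ is
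connected as well. By negative definiteness,
$H_1(\partial W_i)\cong H_1(Z_i\cap Y_0)$. The space $N$ retracts onto
$F\cap Y_0$, and a subcurve of a compact complex curve injects on
first homology. It follows that $\bigoplus H_1(\partial W_i)$ injects
into $H_1(N)$, and so into $H_1(N^\circ)$. The Mayer--Vietoris sequence
now shows that $\bigoplus H_1(W_i)$ injects into $H_1(W)=0$. Since
$\partial W_i$ is connected and nonempty, duality gives
$e(W_i)=1+\mu_i$.

Let $\bar N$ be the normal surface obtained from $N$ by contracting
each $Z_i\cap Y_0$ to a point $x_i$. It is homotopy equivalent to the
space obtained from $W$ by collapsing each $W_i$ to a point, so
$b_1(\bar N)=0$. It also retracts onto a connected curve with $r$
components (a point if $r=0$). Thus $e(\bar N)=1+r$, and
\[
1+\mu=e(\bar N)+\sum_i\bigl(e(W_i)-1\bigr),
\]
which is \eqref{eq:mu}.

The cohomology of $W_i$ is the cohomology of $Z_i$ with coefficients
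in the complex of nearby cycles. So $e(W_i)$ is the integral of
$e(W_p)$ over $Z_i$ with respect to the Euler characteristic, and
Lemma~\ref{lem:local} gives \eqref{eq:euler}. For $j\geq1$ the divisor
$L|_{Y_j}$ is semiample, hence $3e(Y_j^\circ)\geq L^2\cdot Y_j\geq0$ by
Corollary~\ref{cor:delta}.
\end{proof}

In the next lemma $(V,M)$ is either $(V_i,W_i)$, or the pair formed by
the preimage in $\cY$ of a Milnor representative of the smoothing and
by $W$.

\begin{lemma}\label{lem:numerical}
If $\beta\in H^2(V)$ restricts to zero on $M$, then there is a
$\Q$-linear combination $A$ of the compact components $Y_j\subset V$
such that $\beta\cdot\gamma=A\cdot\gamma$ for all compact curves
$\gamma\subset V$.
\end{lemma}
\begin{proof}
Since $b_1(M)=0$, the Wang sequence shows that $\beta$ vanishes on
$V-Y$. Take a resolution of $V$ which is an isomorphism over $V-Y$.
There the pull-back of $\beta$ is the class of a $\Q$-divisor supported
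in the central fiber. By the negativity lemma \cite[Lemma~3.39]{KM},
this divisor is the pull-back of its image in $V$. Finally,
$Y_0\cap V$ is irreducible and $Y$ is principal, so we can eliminate
$Y_0$.
\end{proof}

We will use the following standard fact. If $\phi\colon U\to U'$ is a
modification of an isolated normal threefold singularity $(U',x)$,
and $U$ has rational singularities, then
$(R^1\phi_*\cO_U)_x\cong H^2_x(\cO_{U'})$. Thus $U'$ is
Cohen--Macaulay if and only if $R^1\phi_*\cO_U=0$. As $P_0$ is normal,
$\cP$ is Cohen--Macaulay, and we get
\begin{equation}\label{eq:R1}
R^1\pi_*\cO_\cY=0 .
\end{equation}

\begin{proposition}\label{prop:qhd}
If $Z_i$ is a two-dimensional block with $\mu_i=0$, then the
singularity $(\bar N,x_i)$ has a smoothing with Milnor fiber $W_i$. In
particular it is a $\Q$HD singularity.
\end{proposition}
\begin{proof}
Let $H$ be a $\pi$-ample divisor. Since $H^2(W_i)=0$,
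Lemma~\ref{lem:numerical} gives $A=\sum_{Y_j\subset Z_i}a_jY_j$ with
$H\equiv-A$ on $Z_i$. Put $a_0=0$. For $Y_j\subset Z_i$ we have
\[
0>-H^2\cdot Y_j=A\cdot H\cdot Y_j=\sum_k(a_k-a_j)\,Y_k\cdot Y_j\cdot H ,
\]
so the smallest coefficient is attained only at $a_0$. Hence a
multiple of $A$ is an effective Cartier divisor with support $Z_i$ and
negative normal bundle. By Grauert's criterion \cite{Gr} there is a
contraction $\phi\colon V_i\to V_i'$ of $Z_i$ to an isolated normal
point. The function $t$ descends to $V_i'$, its Milnor fiber is $W_i$,
and its zero fiber has normalization $(\bar N,x_i)$. It remains to
show that this zero fiber is normal, and for this it suffices that
$V_i'$ is Cohen--Macaulay.

Let $I$ and $J$ be the ideal sheaves of $Y_1\cup\cdots\cup Y_m$ and of
$B$. The kernel of $\cO_\cY/(I^k\cap J^k)\to\cO_\cY/I^k$ is supported
on a curve, so this map is surjective on $H^1$. These cohomology
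groups are finite dimensional, hence surjectivity persists in the
inverse limit. By the theorem on formal functions and \eqref{eq:R1},
the limit on the left is zero. The limit on the right contains the
completion of $R^1\phi_*\cO_{V_i}$ as a direct summand. So
$R^1\phi_*\cO_{V_i}=0$, as required.
\end{proof}

Finally we record what happens when the canonical class of the Milnor
fiber is torsion.

\begin{lemma}\label{lem:torsion}
Suppose that $c_1(W)$ is torsion. Then $L\equiv-A$ on $F$, where
$A=\sum_{j\geq1}a_jY_j$ is effective. Either $A=0$ and $(S,0)$ is log
canonical, or the support of $A$ is all of $F$. In the second case
$r=0$ and $F$ is the only block.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:numerical} to $c_1(L)$. Since $-A$ is $\pi$-nef,
the negativity lemma shows that $A$ is effective, and that its support
either contains $F$ or is empty. If $A=0$, then the dlt pair
$(Y_0,D_0)$ is numerically crepant over $P_0$.
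\end{proof}

\section{Counting the nodes}
\label{sec:nodes}

The minimal resolution of $Y_0$ resolves $(S,0)$. A component $E$ of
$D_0$ meets there the other components of $D_0$ in $n_E$ points, and
carries $s_E$ strings of rational curves. We call $E$
\emph{hyperbolic} if $L\cdot E>0$. Our plan is to find a copy of each
hyperbolic curve on a big component, where
Proposition~\ref{prop:weight} applies.

The threefold $\cY^c$ has canonical singularities, and its central
fiber $Y^c$ is semi log canonical \cite{KSB}. The components of $Y^c$
are the images of $Y_0$ and of the big $Y_j$. Each of these $Y_j$ maps
birationally onto the normalization of its image, and $K_{Y_j}+D_j$ is
the pull-back of the canonical class plus the conductor. So the
normalization of the conductor is the disjoint union of the curves
\[
E\subset D_j,\qquad L\cdot E>0,\qquad j=0\ \text{ or }\ Y_j\ \text{big},
\]
each regarded as a curve on its own surface $Y_j$. Since $Y^c$ has
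normal crossings in codimension one, exchanging the two branches
defines an involution $\tau$ of this disjoint union. By
\cite[Proposition~5.12]{K13} the involution preserves the different,
that is, the divisor added to $K_E$ in \eqref{eq:adj}. Consequently
\begin{equation}\label{eq:tau}
w(\tau E)=w(E).
\end{equation}
A hyperbolic curve $E\subset D_0$ will be called \emph{self-glued} if
$\tau E$ also belongs to $Y_0$. (We allow $\tau E=E$.)

\begin{lemma}\label{lem:matched}
Let $Z_i$ be a two-dimensional block. The sum of the weights of the
hyperbolic components of $Z_i\cap Y_0$ which are not self-glued is at
most $13(\mu_i+1)$.
\end{lemma}
\begin{proof}
Let $E$ be such a component, with $\tau E$ belonging to the big
surface $Y_j$. For a general point $y\in\psi(E)$, the connected fiber
$\psi^{-1}(y)$ meets both $E$ and $Y_j$, and meets $B$ in a finite
set. Thus it lies in a single block, and so $Y_j\subset Z_i$. Distinct
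curves $E$ have distinct partners $\tau E$, and all boundary components
of $Y_j$ have nonnegative weight by Lemma~\ref{lem:weight}. By
\eqref{eq:tau}, Lemma~\ref{lem:negative} and
Proposition~\ref{prop:weight}, the sum in question is at most
$13\sum e(Y_j^\circ)$, taken over the big components of $Z_i$. Now
apply \eqref{eq:euler}.
\end{proof}

\begin{lemma}\label{lem:self}
There are at most $2\mu$ self-glued curves. If $c_1(W)$ is torsion,
then there are none.
\end{lemma}
\begin{proof}
Let $G_1,\ldots,G_s\subset\cY^c$ be the distinct images of the
self-glued curves. Each is the image of at most two of them. At a
general point of $G_k$ both branches of $Y^c$ belong to $\psi(Y_0)$.
So $G_k$ is not contained in the image of a big component, and it is
an irreducible component of $\psi(F)$.

By the Mayer--Vietoris sequence there are classes
$\beta_k\in H^2(\psi(F))$ with $\beta_k\cdot G_l=\delta_{kl}$ which
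vanish on the second homology of all other components. We regard them
as classes on a regular neighbourhood of $\psi(F)$, and claim that
their restrictions to $W$ are linearly independent. This will give
$s\leq\mu$.

Suppose that $\beta=\sum c_k\beta_k$ vanishes on $W$. By
Lemma~\ref{lem:numerical}, $\psi^*\beta$ is numerically equal to some
$A=\sum_{j\geq1}a_jY_j$. For $j\geq1$ the cycle $\psi_*(L\cdot Y_j)$ is
zero if $Y_j$ is not big, and lies in $\psi(Y_j)$ if $Y_j$ is big. In
both cases $A\cdot L\cdot Y_j=0$. Hence $A^2\cdot L=0$, and by
Lemma~\ref{lem:negative} the divisor $A$ is $\psi$-exceptional. It is
also numerically trivial on the fibers of $\psi$, so $A=0$ by the
negativity lemma. Evaluating on the self-glued curves shows that all
$c_k$ vanish, which proves the claim.

Now assume that $c_1(W)$ is torsion, and let $A$ be the divisor of
Lemma~\ref{lem:torsion}. If $A=0$, there are no hyperbolic curves.
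Otherwise suppose that $y$ is a general point of some $G_k$. Over a
neighbourhood of $y$ the divisor $A\equiv-L$ is $\psi$-exceptional and
numerically $\psi$-trivial, hence zero. This is impossible, since its
support contains $F\supset\psi^{-1}(y)$.
\end{proof}

We can now prove the first two theorems of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We select some of the exceptional curves of $N\to S$. First select the
$r$ components of $B$. Then consider the two-dimensional blocks $Z_i$
with $\mu_i\geq1$. If $Z_i\cap Y_0$ is irreducible or has no
hyperbolic component, select any one of its components. Otherwise
select all of its hyperbolic components. In the latter case these
curves have $n_E\geq1$, hence weight at least $\frac12$. By
Lemma~\ref{lem:matched}, at most $26(\mu_i+1)\leq52\mu_i$ of them are
not self-glued. By Lemma~\ref{lem:self} and \eqref{eq:mu}, the total
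number of selected curves is at most
\[
r+52\sum_i\mu_i+2\mu\leq54\mu .
\]

Let $S'$ be obtained from $N$ by contracting all other exceptional
curves, and let $D'$ be the image of $D_0$ with the contracted
components omitted. A singular point of $S'$ is of one of three kinds.
It may be a singular point of $Y_0-D_0$, which is a quotient
singularity. It may be the image of $Z_i\cap Y_0$ for a
two-dimensional block with $\mu_i=0$, which is a $\Q$HD singularity by
Proposition~\ref{prop:qhd}. Otherwise it lies on $D'$, because each
$Z_i\cap Y_0$ is connected. Every curve $E$ contracted to such a point
has $(K_{Y_0}+D_0)\cdot E=0$, so $(S',D')$ is numerically log canonical
there. Removing a nonzero boundary through the point strictly
increases all discrepancies over it. Hence $S'$ is numerically log
terminal at the point, and has a quotient singularity there
\cite[Chapter~4]{KM}.
\end{proof}

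\begin{proof}[Proof of Theorem~\ref{thm:gor}]
If $(S,0)$ is log canonical, then $c(\Gamma)\leq2$ by the
classification of these singularities \cite[Section~4.1]{KM}. So by
Lemma~\ref{lem:torsion} we may assume that $F$ is the only block, that
$D_0$ is the whole exceptional curve of $N\to S$, and that some
component of $D_0$ is hyperbolic. Let $\mathcal H$ be the set of
hyperbolic components. Lemmas~\ref{lem:matched} and~\ref{lem:self} give
\[
w_{\mathcal H}:=\sum_{E\in\mathcal H}w(E)\leq13(\mu+1).
\]

By Lemma~\ref{lem:weight}, a component of $D_0$ outside $\mathcal H$
has either $n_E=2$ and weight $0$, or $n_E=1$ and weight $\frac12$. Let
$f$ be the number of components of the second type. The dual graph of
$D_0$ is connected, so $\sum_E(n_E-2)\geq-2$. As
$n_E-2\leq\frac23w(E)$, this gives $f\leq2+\frac23w_{\mathcal H}$.
Therefore
\[
\sum_{E\subset D_0}w(E)=w_{\mathcal H}+\tfrac12f\leq\tfrac43w_{\mathcal H}+1 .
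\]

The minimal resolution of $N$ is a good resolution of $(S,0)$. Let
$\tilde\Gamma$ be its graph. Blowing up does not decrease $c$, so
$c(\Gamma)\leq c(\tilde\Gamma)$. The vertices on the strings do not
contribute to $c(\tilde\Gamma)$, and $E\subset D_0$ contributes
$2g_E-2+n_E+s_E$. If $p_a\geq0$ is the arithmetic genus of $D_0$, then
\[
c(\tilde\Gamma)=2(p_a-1)+\sum_Es_E,\qquad
\sum_Ew(E)=3(p_a-1)+\sum_Es_E .
\]
We conclude that
\[
c(\Gamma)\leq\sum_Ew(E)+1\leq\tfrac{52}3(\mu+1)+2\leq20(\mu+1).
\]
A bound on $c(\Gamma)$ bounds the genera, the number of nodes and
their valencies, which gives the last statement of the theorem.
\end{proof}

\section{Surgery on complex surfaces}
\label{sec:surgery}

For a compact oriented 4-manifold $M$ put $\delta(M)=e(M)-3\sigma(M)$.
If $M$ is closed, this equals $3c_2-c_1^2$, in agreement with the
notation of Section~\ref{sec:log}. We will express $\delta(X_C)$ as a
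sum of nonnegative terms.

\begin{proof}[Proof of Theorem~\ref{thm:bmy}]
Apply the construction of Section~\ref{sec:model} to the smoothing with
Milnor fiber $W$. Let $\tilde P\to P_0$ be the good resolution having
the same graph as $C$. The manifolds $X_C$ and $P_t$ ($t\neq0$) are
obtained from $X$ and $\tilde P$ by replacing the same plumbing with
$W$. By Novikov additivity,
\begin{equation}\label{eq:novikov}
\delta(X_C)-\delta(X)=\delta(P_t)-\delta(\tilde P).
\end{equation}
We have $K_{P_t}^2=L^2\cdot Y=\sum_j(K_{Y_j}+D_j)^2$, and
Lemma~\ref{lem:local} gives $e(P_t)=\sum_je(Y_j^\circ)+\sum_p\mu_p$.
Hence
\begin{equation}\label{eq:sum}
\delta(P_t)=\sum_{j=0}^m\delta(Y_j,D_j)+3\sum_p\mu_p .
\end{equation}

Next we transfer the pair $(Y_0,D_0)$ to $X$. Blow up $\tilde P$
repeatedly at points over $o$, until we reach a good resolution
$\hat P$ which dominates $Y_0$. Perform a sequence of blow-ups of the
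same combinatorial type on $(X,C)$. The result $\hat X$ contains a
curve $\hat C$, the reduced total transform of $C$, with the same
weighted graph as the exceptional curve of $\hat P$. The curves
contracted by $\hat P\to Y_0$ form resolution graphs of smooth points
and of quotient singularities. By Artin's criterion \cite{Ar}, the
corresponding curves of $\hat X$ can be contracted to give a normal
projective surface $X'$. Let $D'$ and $B'$ be the curves on $X'$
corresponding to $D_0$ and $B$. Discrepancies, local fundamental
groups and the changes in $e$ and $K^2$ are all computed from the
graph. Therefore $(X',D')$ is a log surface, $X'-D'$ is singular
exactly when $Y_0-D_0$ is, and
\[
\delta(X',D')-\delta(X)=\delta(Y_0,D_0)-\delta(\tilde P).
\]
Combining this with \eqref{eq:novikov} and \eqref{eq:sum}, we get
\begin{equation}\label{eq:final}
\delta(X_C)=\delta(X',D')+\sum_{j=1}^m\delta(Y_j,D_j)+3\sum_p\mu_p .
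\end{equation}

We check that a positive multiple of $K_{X'}+D'$ is effective. In case
(a) this holds already for $K_{X'}$. In case (b) it holds for
$K_{X'}+D'+B'$, the push-forward of $K_{\hat X}+\hat C$. By
Lemma~\ref{lem:torsion}, either $B'$ is empty, or $K_{X'}+D'$ has
degree zero on every component of the negative definite curve
$D'\cup B'$. In the latter case $K_{X'}+D'$ is $\Q$-linearly equivalent
to a divisor which is effective away from $B'$ and numerically trivial
on $B'$. Such a divisor is effective by negative definiteness.
Corollary~\ref{cor:delta} now shows that every term of
\eqref{eq:final} is nonnegative.

It remains to find a positive term. If $m\geq1$, then by
\eqref{eq:euler} either some $\mu_p$ is positive, or $e(Y_j^\circ)\geq1$
for some $j\geq1$. In the second case $\delta(Y_j,D_j)>0$. This is
clear if $Y_j$ is not big, and otherwise follows from
Lemma~\ref{lem:negative} and Corollary~\ref{cor:delta}. If $m=0$ and
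$Y_0$ is singular, then $\delta(X',D')>0$ by
Corollary~\ref{cor:delta}.

Finally suppose that $m=0$ and $Y_0$ is smooth. The fibers of $\pi$
have dimension at most one, so \eqref{eq:R1} implies
$R^1\pi_*\cO_{Y_0}=0$. Thus $(S,0)$ is rational, and $Y_0$ is a
resolution of it. The smooth surface $X'$ then contains a smooth
rational curve of square $-b<0$. Contracting this curve and applying
Theorem~\ref{thm:langer} with empty boundary gives
\[
K_{X'}^2+\frac{(b-2)^2}b\leq3\Bigl(e(X')-2+\frac1b\Bigr),
\]
that is, $\delta(X')\geq(b+1)^2/b>0$. This completes the proof.
\end{proof}

\section{Two examples}
\label{sec:example}

We close by showing that the form of Theorems~\ref{thm:main}
and~\ref{thm:gor} is forced. In both examples the graph is a tree of
rational curves in which the negative of each framing is at least the
valency of the vertex. The singularities are therefore rational.

\subsection*{Many nodes with Milnor number at most one}
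Take $k\geq3$ copies of the chain $(-2,-5,-3)$, which resolves the
$\Q$HD singularity $\frac1{25}(1,14)$. Join the middle vertex of each
copy to a new vertex of framing $-k$. The resulting graph has $k+1$
nodes, and $c(\Gamma)=2k-2$. Contracting the $k$ chains in the minimal
resolution of a singularity $(S,0)$ with this graph gives a partial
resolution $S'$ with one exceptional curve.

The $\Q$HD smoothings of the $k$ singular points are induced by a
deformation of $S'$, and this blows down to a deformation of $S$
\cite[Section~3]{KSB}. The general fiber $S'_t$ is smooth with $b_2=1$,
and it resolves a surface with at worst rational singularities.
Smoothing these on their Artin components shows that $(S,0)$ has a
smoothing with $\mu\leq1$. Hence Theorem~\ref{thm:gor} fails without
the hypothesis on $c_1(W)$, and no bound in terms of $\mu$ holds for
the number of singular points in Theorem~\ref{thm:main}.

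\subsection*{Linear growth}
Start with a chain of $k$ vertices, attach leaves until each of them
has valency six, and give all vertices framing $-6$. The Artin
component provides a smoothing with $\mu=5k+2$. Let $S'$ be any partial
resolution as in Theorem~\ref{thm:main}, and consider the centers of
its exceptional curves on the minimal resolution of $S$.

Suppose that a node and its six neighbours contain none of these
centers. Then these seven curves appear unchanged in the minimal
resolution of a singular point of $S'$. This is impossible, since the
graph of a quotient or $\Q$HD singularity has no vertex of valency
greater than four \cite{SSW}. A center lies on at most two adjacent
curves, so it accounts for at most four nodes. Therefore $S'$ has at
least $k/4=(\mu-2)/20$ exceptional curves.

\begin{remark}
The best constants in Theorems~\ref{thm:main} and~\ref{thm:gor} are
not known. For $\mu=0$ there is at most one node \cite{BPSS, PSh}, and
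it is natural to ask whether the hypothesis of Theorem~\ref{thm:gor}
always limits the number of nodes to $\mu+1$. The proof of
Theorem~\ref{thm:bmy} uses in an essential way that $X$ and $C$ are
holomorphic, and it leaves the general symplectic BMY inequality open.
It does show that an attempt to reach the BMY line by a single surgery
of this type on a projective surface of nonnegative Kodaira dimension
must use a configuration which is not holomorphic.
\end{remark}

\end{document}
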